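\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,mdframed,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Split}{\mathtt{Split}}
\newcommand{\Search}{\mathtt{Search}}
\newcommand{\Jump}{\mathtt{Jump}}

\title{Distance Preservers under $k$ Edge Faults:\\
Optimal Size in Conditionally Optimal Subcubic Time}
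\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast one can sparsify an undirected unweighted graph while preserving all distances from a source set $S$ under any $k$ edge failures. Parter and Petruschka recently answered this question for \emph{color faults}, where the failing edges form one of a prescribed collection of disjoint classes. In the classical model, where any $k$ edges may fail, the fastest construction for $k\ge 2$ takes $\tO(mn)$ time, which is cubic on dense graphs.

We prove the following in the classical model, for every fixed $k$:
\begin{itemize}[itemsep=0pt]
\item A deterministic combinatorial algorithm builds a fault-tolerant $S\times V$ distance preserver in $\tO(n^{3-\frac1{k+1}}|S|^{\frac1{k+1}})$ time.\footnote{Throughout, $k$ is a constant. The notation $\tO(\cdot)$ hides a factor $\log^{c}n$, where $c$ depends only on $k$.}
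\item Its output has $\tO(n^{2-\frac1{k+1}}|S|^{\frac1{k+1}})$ edges, matching Parter's lower bound.
\item As a function of $n$ and $|S|$, the running time is optimal under the combinatorial Boolean Matrix Multiplication (BMM) conjecture.
\end{itemize}
The algorithm never enumerates fault sets. It performs a binary search on the \emph{length} of the unknown replacement path, and every step at which this search fails places a fault on a known path. One such search serves a whole cluster of targets.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G=(V,E)$ be an undirected unweighted graph with $n$ vertices and $m$ edges. A \emph{distance preserver}~\cite{CE06} is a subgraph that retains the exact distances between specified pairs of vertices. Parter and Peleg~\cite{PP13} initiated the study of preservers that retain all distances from a set of sources, and continue to do so after failures.

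\begin{definition}
Let $S\subseteq V$. A subgraph $H$ of $G$ is a \emph{$k$-fault-tolerant ($k$-FT) $S\times V$ distance preserver} if $\dist_{H-F}(s,t)=\dist_{G-F}(s,t)$ for all $s\in S$, $t\in V$ and $F\subseteq E$ with $|F|\le k$.
\end{definition}

Such preservers may need $\Omega(n^{2-\frac1{k+1}}|S|^{\frac1{k+1}})$ edges~\cite{Par15}. Matching constructions were given for $k\le2$ in~\cite{PP13,Par15,GK17}. For general $k$, Bodwin, Grandoni, Parter and Vassilevska Williams~\cite{BGPW17} obtained $\tO(n^{2-1/2^k}|S|^{1/2^k})$ edges in $\tO(mn)$ randomized time; see also~\cite{BP23}.

Parter and Petruschka~\cite{PP25} determined both the size and the construction time in the \emph{color fault-tolerant} (CFT) model. There, the edges or vertices are partitioned into classes of size at most $k$, and one class fails. They obtain the size of the above lower bound in $\tO(m\cdot n^{1-\frac1{k+1}}|S|^{\frac1{k+1}})$ randomized time, and prove that this time is conditionally optimal for combinatorial algorithms. Their algorithm relies on each element belonging to just one failure scenario. In the classical model an edge belongs to about $m^{k-1}$ scenarios. To our knowledge, for no $k\ge2$ was a combinatorial algorithm known that reaches $n^{2-\epsilon}$ edges in $n^{3-\epsilon}$ time, even for one source.

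\paragraph{Main Results.}
We show that on dense graphs, arbitrary edge faults are no more expensive than color faults.

\begin{theorem}\label{thm:main}
For every fixed $k\ge1$ there is a deterministic combinatorial algorithm that, given $G$ and a nonempty $S\subseteq V$, runs in $\tO(n^{3-\frac1{k+1}}|S|^{\frac1{k+1}})$ time and outputs a $k$-FT $S\times V$ distance preserver with $\tO(n^{2-\frac1{k+1}}|S|^{\frac1{k+1}})$ edges.
\end{theorem}

If $m$ is already within the size bound, we can return $G$. Otherwise the stated time is $\tO(mn)$, so the algorithm is never slower than that of~\cite{BGPW17}, up to polylogarithmic factors. The lower bound of~\cite{PP25} shows that the exponent of the running time is the right one.

\begin{theorem}[Informal statement of Theorem~\ref{thm:lower}]
Unless the combinatorial BMM conjecture fails, no combinatorial algorithm polynomially improves the time bound of Theorem~\ref{thm:main}, even if it may output $n^{2-\epsilon}$ edges.
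\end{theorem}

Fast algorithms for the related \emph{replacement paths} problem are known for one fault and many sources~\cite{HI26}, and for several faults and one pair of vertices~\cite{CZ24,NV26,HT26}. Our setting has several faults and all targets at once.

We use several existing ideas. Landmarks at decreasing distance thresholds come from~\cite{BGPW17,PP25}, and we combine them with the restoration lemma of~\cite{ABKCM02}. Preferring the earliest divergence from a path is central to~\cite{Par15,GK17}. Dyadic decompositions of shortest paths are standard in distance oracles with failures~\cite{DP09,CCFK17}, and clustering high-degree vertices into stars is standard for additive spanners~\cite{ACIM99}. The main new ingredient is the recursion in Step~3 of Section~\ref{sec:description}.

\paragraph{Other FT Structures.}
Theorem~\ref{thm:main} yields $k$-FT $+2$ spanners with $\tO(n^{2-\frac1{k+2}})$ edges in $\tO(n^{3-\frac1{k+2}})$ time (Appendix~\ref{app:spanner}). It also gives a single-source distance data structure with conditionally optimal preprocessing (Remark~\ref{rem:ds}). Since a $k$-FT preserver is a CFT preserver for every edge coloring with classes of size at most $k$, it answers the derandomization question of~\cite{PP25} for dense edge-colored graphs and fixed $k$.

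\paragraph{Concluding Remarks.}
Our time bound is tight in terms of $n$ and $|S|$, but not for every density. When $m\ll n^2$, it exceeds the lower bound of~\cite{PP25} by a factor of $n^2/m$, which is at most $(n/|S|)^{1/(k+1)}$ whenever sparsification is needed. We do not handle vertex faults or directed graphs, and the exponent hidden in $\tO(\cdot)$ grows very rapidly with $k$. Removing these restrictions is left open.

\section{Preliminaries}

Graphs are simple and logarithms are in base $2$. A \emph{fault set} is a set $F\subseteq E$ with $|F|\le k$, and its edges are \emph{faulty}. We write $|P|$ for the length of a walk and $\circ$ for concatenation. We set
\[
q:=(n/|S|)^{1/(k+1)},
\]
so our goal is size $\tO(n^2/q)$ in time $\tO(n^3/q)$.

\begin{lemma}[Restoration lemma~\cite{ABKCM02}]\label{lem:restore}
Let $F$ be a fault set and let $s,t$ be connected in $G-F$. Some shortest $s$--$t$ path in $G-F$ has the form $P_k\circ e_k\circ P_{k-1}\circ\dots\circ e_1\circ P_0$, where each $P_i$ is a shortest path of $G$ (possibly a single vertex) and each $e_i$ is one edge or empty.
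\end{lemma}

A \emph{track} is a simple path with one distinguished edge, its \emph{pivot}. A \emph{passage} of the track is a subpath containing the pivot. In an undirected graph, a passage may be traversed in either direction.

\begin{lemma}\label{lem:tracks}
For every simple path $P$ there are families $\cT_\ell(P)$, $0\le\ell\le\log|P|$, each consisting of vertex-disjoint tracks contained in $P$, such that every subpath of $P$ with at least one edge is a passage of a track in one of the families.
\end{lemma}
\begin{proof}
Number the edges $1,\dots,|P|$. For each odd multiple $\mu\le|P|$ of $2^\ell$, put in $\cT_\ell(P)$ the track with pivot $\mu$ formed by the edges $i$ with $|i-\mu|<2^\ell$. Consecutive tracks are separated by an edge. Given a subpath, choose its edge $\mu$ divisible by the largest power of two, say $2^\ell$. The numbers $\mu\pm2^\ell$ are divisible by $2^{\ell+1}$, so the subpath contains neither of them.
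\end{proof}

We also use the greedy hitting set algorithm. Given at most $n$ subsets of $V$, each of size at least $h$, it finds $O(\frac nh\log n)$ vertices meeting all of them, in time near-linear in the input size.

\section{Algorithm for Multi-Source FT Distance Preservers}

\subsection{Framework and Overview}

As in earlier work~\cite{PP13,BGPW17,PP25}, it is enough to collect last edges.

\begin{observation}[Last edge observation]\label{obs:last}
Suppose that for every fault set $F$, every $s\in S$ and every $t\ne s$ connected to $s$ in $G-F$, the subgraph $H$ contains the last edge of some shortest $s$--$t$ path in $G-F$. Then $H$ is a $k$-FT $S\times V$ distance preserver.
\end{observation}
\begin{proof}
Fix $s$ and $F$, and induct on $\dist_{G-F}(s,t)$. The promised edge joins $t$ to a vertex that is one step closer to $s$.
\end{proof}

\paragraph{Rounds.}
The algorithm works in rounds, each of which roughly halves the number of edges.

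\begin{lemma}\label{lem:round}
If $m\ge8kn$, then a $k$-FT $S\times V$ distance preserver with at most $m/2+\tO(n^2/q)$ edges can be computed deterministically in $\tO(n^3/q)$ time.
\end{lemma}

A preserver of a preserver of $G$ is a preserver of $G$. Theorem~\ref{thm:main} therefore follows by applying Lemma~\ref{lem:round} repeatedly, for $\lceil2\log n\rceil$ rounds or until fewer than $8kn$ edges remain. From now on we describe one round, and $G$ is its input.

\paragraph{Levels.}
Our landmarks are chosen by deterministic ball growing~\cite{Awe85}.

\begin{lemma}\label{lem:landmarks}
For $L\ge1$, one can find in $O(m+n)$ time a set $A$ of $O(\frac nL\log n)$ vertices such that every shortest path of $G$ of length at least $L$ contains a vertex of $A$ other than its last vertex.
\end{lemma}
\begin{proof}
Let $\epsilon=4\log n/L$. If $\epsilon\ge1$, take $A=V$. Otherwise, grow a BFS ball from any remaining vertex until the next layer has at most $\epsilon$ times as many vertices as the ball. Put that layer in $A$, delete the ball and the layer, and repeat. Then $|A|\le\epsilon n$. The radius $\rho$ of each ball satisfies $(1+\epsilon)^\rho\le n$, so $\rho\le L/4$. Each component of $G-A$ lies in one ball, so its vertices are within distance $L/2$ in $G$. A shortest path of length at least $L$, with its last vertex removed, has endpoints at distance at least $L-1>L/2$. Hence it meets $A$.
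\end{proof}

For $0\le j<k$, let $A_j$ be the set given by Lemma~\ref{lem:landmarks} for $L=q^{j+1}$, and let $A_k=S$. Put $\Delta_j=\lceil4kq^j\rceil+2$. Since $|S|q^k=n/q$, we have
\begin{equation}\label{eq:budget}
\sum_{j=0}^k|A_j|\,\Delta_j=\tO(n/q).
\end{equation}

\begin{lemma}\label{lem:level}
Let $F$ be a fault set, and let $s\in S$ and $t\ne s$ be connected in $G-F$. There are $j$ and $z\in A_j\setminus\{t\}$ such that $z$ lies on a shortest $s$--$t$ path in $G-F$ and
\[
\dist_{G-F}(z,t)\le\dist_G(z,t)+\Delta_j-2.
\]
\end{lemma}
\begin{proof}
Take the path of Lemma~\ref{lem:restore}. Let $j<k$ be the smallest index with $|P_j|\ge q^{j+1}$, and let $z\in A_j$ be a vertex of $P_j$ other than its last. If there is no such index, let $j=k$ and $z=s$. Let $x$ be the last vertex of $P_j$. The part of the path after $x$ has length $\lambda\le\sum_{i<j}(q^{i+1}+1)\le2kq^j$. Thus $\dist_{G-F}(z,t)=\dist_G(z,x)+\lambda\le\dist_G(z,t)+2\lambda$.
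\end{proof}

It remains to handle paths from a landmark whose \emph{excess} over the fault-free distance is at most $\Delta$. By~\eqref{eq:budget}, we can spend $\tO(\Delta)$ edges per target on them.

\paragraph{Handling Constant Excess.}
The walks of constant excess form a DAG with $O(m)$ arcs, in which a faulty edge has $O(1)$ copies. Preserving them is a fault-tolerant \emph{reachability} problem, which we solve for all targets together in near-linear time.

\paragraph{Reducing the Excess.}
Suppose the unknown path follows a known path, the \emph{stem}, and leaves it at an unknown exit. Find the earliest exit from which the target can be reached with half the allowed excess, and call the resulting path the \emph{competitor}. If the unknown path exits earlier, its excess is in the upper half of the range. Otherwise, the competitor's part of the stem is intact. If the rest of the competitor is intact too, the excess is essentially in the lower half.

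In the remaining case, a fault lies on the competitor. We cut the competitor into tracks, so that the unknown path uses only a few of them. Once a later competitor identifies a faulty track, we either discard that track or make it the new stem. These events occur a constant number of times along a branch. We thus obtain $\tO(\Delta)$ subproblems of constant excess.

\paragraph{Sharing among Targets.}
Running this recursion separately for each target would be too slow. However, a competitor to one target bounds the distance to every nearby target up to an additive constant. The vertices of degree $\Omega(m/n)$ can be grouped into $\tO(n^2/m)$ stars, and the edges at all other vertices can be kept. One $O(m)$-time search per star costs $\tO(n^2)$ in total, and by~\eqref{eq:budget} we need only $\tO(n/q)$ searches per star.

\subsection{Algorithm Description for One Round}\label{sec:description}

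\paragraph{Step 1: Landmarks and Light Edges.}
Compute $A_0,\dots,A_k$. Let $\delta=m/n\ge8k$. Call a vertex \emph{heavy} if its degree is at least $\delta/2$, and \emph{light} otherwise. Add to $H$ all edges incident to light vertices.

\paragraph{Step 2: Clusters.}
For $i=1,\dots,2k+1$, assign to each heavy vertex $t$ a neighbor $c_i(t)$ distinct from $c_1(t),\dots,c_{i-1}(t)$. There are at least $\delta/4$ candidates each time, so a greedy hitting set lets us use only $O(\frac n\delta\log n)$ different centers. The \emph{clusters} are the nonempty sets $\{t:c_i(t)=c\}$, over all $i$ and $c$.

The remaining steps are run for every cluster $K$, every level $j$ and every $z\in A_j$.

\paragraph{Step 3: Splitting into Templates.}
A template describes a restricted set of walks in $G$.

\begin{definition}[Templates and routes]
A \emph{template} $I$ consists of
\begin{itemize}[itemsep=0pt]
\item a path $(x_0,\dots,x_h)$, the \emph{stem}, and a number $a\in\{0,1\}$ with $a\le h$;
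\item a set $B\subseteq E$ of \emph{base edges};
\item a sequence $(\cT_1,\dots,\cT_r)$, $r\ge0$, of families of vertex-disjoint tracks.
\end{itemize}
A \emph{route} of $I$ is a walk, given together with a decomposition
\[
(x_0,\dots,x_i)\circ R_0\circ\gamma_1\circ R_1\circ\dots\circ\gamma_r\circ R_r .
\]
Here $a\le i\le h$ is the \emph{exit}, each \emph{base piece} $R_p$ is a possibly empty walk in $(V,B)$, and each $\gamma_p$ is a passage of a track in $\cT_p$. Let $\opt(I)$ be the minimum length of a route ending in $K$, or $\infty$ if there is none.
\end{definition}

Routes are represented by a directed \emph{route graph} $\hat G(I)$. It contains a directed copy of the stem, layers $0,\dots,r$ that are bidirected copies of $(V,B)$, and two oppositely directed copies of each track of each $\cT_p$. All these arcs have length $1$. Arcs of length $0$ join copies of the same vertex:
\begin{itemize}[itemsep=0pt]
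\item from the stem vertices $x_a,\dots,x_h$ to layer $0$;
\item from layer $p-1$ to the vertices before the pivot on each directed track of $\cT_p$;
\item from the vertices after the pivot on these tracks to layer $p$.
\end{itemize}
The routes are exactly the walks from the stem copy of $x_0$ to layer $r$. Each vertex of $G$ has $O(r+1)$ copies, and each edge has at most $4r+3$.

Let $I_0$ be the template with stem $(z)$, $a=0$, $B=E$ and $r=0$. We run $\Split(I_0,\Delta_j)$, defined as follows.

\begin{mdframed}
\begin{center}\textbf{Procedure $\Split(I,\Delta)$}\end{center}
If $\opt(I)=\infty$, stop. If $\Delta\le4$, output $I$ and stop.

Otherwise, let $i^*$ be the smallest exit of a route ending in $K$ of length at most $\opt(I)+\lfloor\Delta/2\rfloor$. Let the \emph{competitor} $Q$ be a shortest route ending in $K$ with exit $i^*$. Put $\Delta'=\lfloor\Delta/2\rfloor+2$. Recurse on \emph{all} of the following.

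\medskip\noindent\emph{Halving moves}, with parameter $\Delta'$:
\begin{enumerate}[label=(H\arabic*),itemsep=0pt,topsep=2pt]
\item The template $I$ itself.
\item If $i^*>a$, the template with its stem cut to $(x_0,\dots,x_{i^*-1})$.
\end{enumerate}
\emph{Track moves}, with parameter $\Delta$. For each $1\le p\le r$, let $g\in\cT_p$ be the track of the $p$-th passage of $Q$.
\begin{enumerate}[label=(T\arabic*),itemsep=0pt,topsep=2pt]
\item Remove $g$ from $\cT_p$.
\item For each orientation of $g$, take as the new stem the part of $g$ from the pivot onward, including the pivot. Set $a=1$, keep $B$, and keep only $(\cT_{p+1},\dots,\cT_r)$.
\end{enumerate}
\emph{Base moves}, with parameter $\Delta$. For each nonempty base piece $P$ of $Q$:
\begin{enumerate}[label=(B),itemsep=0pt,topsep=2pt]
\item Remove the edges of $P$ from $B$. In each of the $r+1$ positions before, between and after $\cT_1,\dots,\cT_r$, insert a sequence of at most $k+1$ families of the form $\cT_\ell(P)$. Try all choices of these sequences.
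\end{enumerate}
A move is skipped if its branch would then contain more than $k$ base moves or more than $k(k+2)^k$ track moves.
\end{mdframed}

Each base piece of $Q$ is a shortest path in $(V,B)$, since otherwise $Q$ could be shortened. In particular it is simple, and Lemma~\ref{lem:tracks} applies to it.

\paragraph{Step 4: Constructing DAGs.}
For each output template $I$, let $\phi(u)$ be the distance to $u$ in $\hat G(I)$ from the stem copy of $x_0$. The graph $\cD(I)$ has a node $(u,\lambda)$ for each reachable $u$ and each integer $\phi(u)\le\lambda\le\phi(u)+4$. An arc $u\to u'$ of length $w$ gives the arcs $(u,\lambda)\to(u',\lambda+w)$ for which both nodes exist. The root is the stem copy of $x_0$ paired with $\lambda=0$. Since the arcs of length $0$ form no cycle, $\cD(I)$ is acyclic.

\paragraph{Step 5: Selecting Edges.}
We use the following tool, proved in Appendix~\ref{app:reach}.

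\begin{lemma}\label{lem:reach}
Fix $f\ge0$. Given a rooted DAG $\cD$ with $N$ nodes and $M$ arcs, one can deterministically compute in $(N+M)\log^{O(1)}N$ time a subgraph $\cH$ of maximum in-degree $\log^{O(1)}N$ with the following property. For every set $\Phi$ of at most $f$ arcs, the root reaches the same nodes in $\cH-\Phi$ as in $\cD-\Phi$.
\end{lemma}

Apply it to each $\cD(I)$ with $f=5k(4r+3)$, obtaining $\cH(I)$. For each $t\in K$, add to $H$ every edge of $G$ that has a copy in $\cH(I)$ entering a copy of $t$. This completes the round.

\subsection{Size and Running Time Analysis}

\begin{lemma}\label{lem:count}
The recursion tree of $\Split(I_0,\Delta)$ has $\tO(\Delta)$ nodes. Every template in it has $r<(k+2)^k$, and each branch inserts fewer than $(k+2)^k$ families in total.
\end{lemma}
\begin{proof}
A base move multiplies $r+1$ by at most $k+2$, and no other move increases $r$. Hence $r+1\le(k+2)^b$ after $b$ base moves. The number of families inserted along a branch is at most $\sum_{b<k}(k+1)(k+2)^b=(k+2)^k-1$.

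It follows that a call has at most $\beta=\log^{O(1)}n$ track and base moves, and a branch has at most $\theta=k+k(k+2)^k$ of them. Halving moves occur only when $\Delta\ge5$, and satisfy $\Delta'-4\le(\Delta-4)/2$. So a branch has at most $\eta=\lfloor\log\Delta\rfloor+1$ halving moves.

A node is determined by its binary string of halving moves, together with the position and identity of each other move. There are at most $2^{\eta+1}(\theta+1)\big((\eta+1)\beta\big)^\theta=\tO(\Delta)$ possibilities.
\end{proof}

Since $r=O(1)$, every route graph and every $\cD(I)$ has size $O(m)$. One backward search in $\hat G(I)$, from the copies of $K$ in layer $r$, gives the best route for every exit. It therefore gives $\opt(I)$, $i^*$ and $Q$ in $O(m)$ time. Steps 4 and 5 take $\tO(m)$ time per output template. By Lemma~\ref{lem:count} and~\eqref{eq:budget}, each cluster generates $\tO(n/q)$ templates. There are $\tO(n/\delta)=\tO(n^2/m)$ clusters, so the round takes time
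\[
\tO\Big(\frac{n^2}{m}\cdot\frac nq\cdot m\Big)=\tO(n^3/q).
\]

Step 1 adds at most $n\delta/2=m/2$ edges. Each output template adds $\tO(1)$ edges per vertex of its cluster, and each vertex belongs to at most $2k+1$ clusters. Hence $|E(H)|\le m/2+\tO(n^2/q)$.

\subsection{Correctness}

Fix a fault set $F$, a source $s\in S$, and $t\ne s$ connected to $s$ in $G-F$. We verify the hypothesis of Observation~\ref{obs:last}. If $t$ is light, all its edges are in $H$, so assume it is heavy.

An edge has the form $\{v,c_i(v)\}$ for at most two indices $i$, one for each endpoint. So for some $i\le2k+1$, no edge $\{v,c_i(v)\}$ is faulty. Let $K$ be the cluster of $t$ for this index. Then
\begin{equation}\label{eq:cluster}
\dist_{G-F}(t',t)\le2\qquad\text{for all }t'\in K.
\end{equation}
Take $j$ and $z$ from Lemma~\ref{lem:level}, and consider the execution for $K$, $j$ and $z$.

\begin{definition}
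A \emph{witness} for $(I,\Delta)$ is a route $R$ of $I$ such that
\begin{enumerate}[label=(\arabic*),itemsep=0pt]
\item $R$ is a suffix, with at least one edge, of a shortest $s$--$t$ path in $G-F$;
\item $|R|\le\opt(I)+\Delta$.
\end{enumerate}
\end{definition}

By~\eqref{eq:cluster}, $\dist_G(z,t)\le\opt(I_0)+2$. Lemma~\ref{lem:level} thus provides a witness for $(I_0,\Delta_j)$. We show that a witness survives along some branch. Let $\Psi(I)$ count the pairs $(p,g)$ such that $g\in\cT_p$ contains a faulty edge.

\begin{lemma}\label{lem:descend}
If $(I,\Delta)$ has a witness and $\Delta\ge5$, then a pair with a witness is produced by one of the following:
\begin{itemize}[itemsep=0pt]
\item a halving move;
\item a track move that decreases $\Psi$;
\item a base move that removes a faulty edge from $B$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $R$ be the witness and $i$ its exit. Note that $|R|=\dist_{G-F}(x_0,t)$, and that $\opt(I)$ is finite because $t\in K$. In each case, $I'$ denotes the new template.

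\medskip\noindent\emph{Case 1: $i<i^*$.}
Then $R$ is a route of the template $I'$ produced by (H2). By the choice of $i^*$, we have $\opt(I')\ge\opt(I)+\lfloor\Delta/2\rfloor+1$. Hence $|R|\le\opt(I')+\Delta'$.

\medskip
From now on $i\ge i^*$. The stem part of $Q$ is then a prefix of $R$, so it has no faulty edge.

\medskip\noindent\emph{Case 2: $Q$ has no faulty edge.}
By~\eqref{eq:cluster}, $|R|\le|Q|+2\le\opt(I)+\Delta'$. So $R$ remains a witness after (H1).

\medskip\noindent\emph{Case 3: the $p$-th passage of $Q$ has a faulty edge.}
Let $g$ be its track. Both track moves for $p$ remove the pair $(p,g)$ and add no tracks, so they decrease $\Psi$. If the $p$-th passage of $R$ is not on $g$, apply (T1). The route $R$ survives and $\opt$ does not decrease.

Otherwise, write $R=R'\circ R''$, where $R''$ starts with the pivot of this passage. Apply (T2) with the orientation in which $R$ traverses $g$. Then $R''$ is a route of $I'$ and has at least one edge. For every route $W$ of $I'$, the walk $R'\circ W$ is a route of $I$: since $a=1$ in $I'$, the stem part of $W$ contains the pivot and completes the $p$-th passage. Thus $\opt(I)\le|R'|+\opt(I')$, and
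\[
|R''|=|R|-|R'|\le\opt(I)+\Delta-|R'|\le\opt(I')+\Delta .
\]

\noindent\emph{Case 4: a base piece $P$ of $Q$ has a faulty edge.}
Deleting $F$ cuts $P$ into at most $k+1$ intervals. We modify each base piece $R_p$ of $R$ as follows. Follow $R_p$ until it reaches a vertex of $P$, say in the interval $J$. Walk along $J$ to the last vertex of $R_p$ that lies in $J$, and continue along $R_p$ in the same manner.

Since $P$ is a shortest path in $(V,B)$, the new piece is no longer than $R_p$, and it avoids $F$. It visits each interval at most once, so its edges on $P$ form at most $k+1$ subpaths. The modified route is again a shortest $x_0$--$t$ path in $G-F$, and hence still a witness.

By Lemma~\ref{lem:tracks}, each of these subpaths is a passage of a track in some $\cT_\ell(P)$. So the modified route is a route of one of the templates $I'$ produced by (B) for $P$. Every route of $I'$ is also a route of $I$, because the inserted tracks consist of edges of $B$. Hence $\opt(I')\ge\opt(I)$, and we have a witness for $(I',\Delta)$.
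\end{proof}

Follow the moves given by Lemma~\ref{lem:descend}, starting at $(I_0,\Delta_j)$. The set $B$ never grows, so there are at most $k$ base moves. Initially $\Psi=0$, and it increases only when families are inserted. Each inserted family has vertex-disjoint tracks and so adds at most $k$ to $\Psi$. By Lemma~\ref{lem:count}, there are at most $k(k+2)^k$ track moves. Thus none of our moves is skipped, and the branch ends at an output template $I$ with a witness $R$ satisfying $|R|\le\opt(I)+4$.

\begin{lemma}
The subgraph $H$ contains the last edge of a shortest $s$--$t$ path in $G-F$.
\end{lemma}
\begin{proof}
Let $\hat t$ be the copy of $t$ in layer $r$, and view $R$ as a walk to $\hat t$ in $\hat G(I)$. Since $t\in K$, we have $|R|\le\phi(\hat t)+4$. Every prefix of $R$ ending at a vertex $u$ has length at most $\phi(u)+4$, since otherwise replacing it would give a walk to $\hat t$ shorter than $\phi(\hat t)$. So $R$ lifts to a path from the root to $(\hat t,|R|)$ in $\cD(I)$.

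Let $\Phi$ be the set of arcs of $\cD(I)$ that are copies of faulty edges. Then $|\Phi|\le5k(4r+3)$, and the lifted path avoids $\Phi$. By Lemma~\ref{lem:reach}, the root reaches $(\hat t,|R|)$ in $\cH(I)-\Phi$. This path projects to an $x_0$--$t$ walk in $G-F$ of length $|R|\ge1$, whose last edge was added in Step 5. Substituting this walk for $R$ in the shortest $s$--$t$ path proves the lemma.
\end{proof}

This proves Lemma~\ref{lem:round}, and with it Theorem~\ref{thm:main}.

\section{Lower Bounds for Multi-Source FT Distance Preservers}

The size bound of Theorem~\ref{thm:main} is optimal up to polylogarithmic factors by~\cite{Par15}. The time lower bound is due to Parter and Petruschka; we record the form that matches our algorithm.

\begin{conjecture}[Combinatorial BMM; see~\cite{VW18}]\label{conj:bmm}
For no $\epsilon>0$ can a combinatorial algorithm multiply two $n\times n$ Boolean matrices in $O(n^{3-\epsilon})$ time.
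\end{conjecture}

\begin{theorem}[Consequence of~\cite{PP25}]\label{thm:lower}
Fix $k\ge1$, $b\in[0,1)$ and $\epsilon>0$. Suppose a combinatorial algorithm, given an $n$-vertex graph and $n^{b+o(1)}$ sources, computes a $k$-FT $S\times V$ distance preserver with $O(n^{2-\epsilon})$ edges in $O(n^{3-\frac{1-b}{k+1}-\epsilon})$ time. Then Conjecture~\ref{conj:bmm} is false.
\end{theorem}
\begin{proof}
The dense case of the conditional lower bound in~\cite[Section~4.3]{PP25} is this statement for CFT preservers of edge-colored graphs with color classes of size at most $k$. A $k$-FT preserver of the underlying uncolored graph is such a CFT preserver.
\end{proof}

\begin{remark}\label{rem:ds}
Given $s\in S$ and a fault set $F$, a BFS in $H-F$ reports all distances from $s$ in $G-F$. This is a deterministic data structure with preprocessing time $\tO(n^3/q)$ and query time $\tO(n^2/q)$. As noted in~\cite{PP25}, their lower bound also applies to the preprocessing time of combinatorial data structures with query time $O(n^{2-\epsilon})$. So our preprocessing time is conditionally optimal as well.
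\end{remark}

{\small
\begin{thebibliography}{ABKCM02}
\bibitem[ABKCM02]{ABKCM02} Y.~Afek, A.~Bremler-Barr, H.~Kaplan, E.~Cohen, and M.~Merritt. Restoration by path concatenation: fast recovery of MPLS paths. \emph{Distributed Comput.}, 15(4):273--283, 2002.
\bibitem[ACIM99]{ACIM99} D.~Aingworth, C.~Chekuri, P.~Indyk, and R.~Motwani. Fast estimation of diameter and shortest paths (without matrix multiplication). \emph{SIAM J. Comput.}, 28(4), 1999.
\bibitem[Awe85]{Awe85} B.~Awerbuch. Complexity of network synchronization. \emph{J. ACM}, 32(4), 1985.
\bibitem[BCR18]{BCR18} S.~Baswana, K.~Choudhary, and L.~Roditty. Fault-tolerant subgraph for single-source reachability: general and optimal. \emph{SIAM J. Comput.}, 47(1):80--95, 2018.
\bibitem[BGPW17]{BGPW17} G.~Bodwin, F.~Grandoni, M.~Parter, and V.~Vassilevska Williams. Preserving distances in very faulty graphs. In \emph{ICALP}, 2017.
\bibitem[BP23]{BP23} G.~Bodwin and M.~Parter. Restorable shortest path tiebreaking for edge-faulty graphs. \emph{J. ACM}, 70(5), 2023.
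\bibitem[CCFK17]{CCFK17} S.~Chechik, S.~Cohen, A.~Fiat, and H.~Kaplan. $(1+\epsilon)$-approximate $f$-sensitive distance oracles. In \emph{SODA}, 2017.
\bibitem[CE06]{CE06} D.~Coppersmith and M.~Elkin. Sparse sourcewise and pairwise distance preservers. \emph{SIAM J. Discrete Math.}, 20(2):463--501, 2006.
\bibitem[CZ24]{CZ24} S.~Chechik and T.~Zhang. Faster algorithms for dual-failure replacement paths. In \emph{ICALP}, 2024.
\bibitem[DP09]{DP09} R.~Duan and S.~Pettie. Dual-failure distance and connectivity oracles. In \emph{SODA}, 2009.
\bibitem[GK17]{GK17} M.~Gupta and S.~Khan. Multiple source dual fault tolerant BFS trees. In \emph{ICALP}, 2017.
\bibitem[HI26]{HI26} K.~Harada and T.~Izumi. A simple algorithm for the directed multiple source replacement paths problem. arXiv:2608.16615, 2026.
\bibitem[HT26]{HT26} K.~Harada and T.~Terao. A simple optimal algorithm for directed multi-failure replacement paths. arXiv:2611.29061, 2026.
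\bibitem[NV26]{NV26} J.~Nogler and V.~Vassilevska Williams. Undirected replacement paths: dual fault reduces to single source. arXiv:2605.02114, 2026.
\bibitem[Par15]{Par15} M.~Parter. Dual failure resilient BFS structure. In \emph{PODC}, 2015.
\bibitem[PP13]{PP13} M.~Parter and D.~Peleg. Sparse fault-tolerant BFS trees. In \emph{ESA}, 2013.
\bibitem[PP25]{PP25} M.~Parter and A.~Petruschka. Color fault-tolerant distance preservers: \~Optimal size in conditionally \~Optimal time. arXiv:2504.17868, 2025.
\bibitem[ST83]{ST83} D.~Sleator and R.~Tarjan. A data structure for dynamic trees. \emph{J. Comput. Syst. Sci.}, 26(3), 1983.
\bibitem[VW18]{VW18} V.~Vassilevska Williams and R.~Williams. Subcubic equivalences between path, matrix, and triangle problems. \emph{J. ACM}, 65(5), 2018.
\end{thebibliography}}

\appendix

\section{Application: FT $+2$ Spanners}\label{app:spanner}

A subgraph $H$ is a \emph{$k$-FT $+2$ spanner} if $\dist_{H-F}(u,v)\le\dist_{G-F}(u,v)+2$ for all $u,v\in V$ and all fault sets $F$. We use the reduction of~\cite{BGPW17}.

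\begin{theorem}
For every fixed $k$, a $k$-FT $+2$ spanner with $\tO(n^{2-\frac1{k+2}})$ edges can be computed deterministically in $\tO(n^{3-\frac1{k+2}})$ time.
\end{theorem}
\begin{proof}
Let $L=n^{\frac{k+1}{k+2}}+2k$. Using $k+1$ greedy hitting sets, find a nonempty set $S$ of $\tO(n^{\frac1{k+2}})$ vertices containing $k+1$ neighbors of every vertex of degree at least $L$. Let $H$ consist of the preserver of Theorem~\ref{thm:main} for $S$, together with all edges incident to vertices of degree less than $L$. The size and time bounds follow.

A shortest $u$--$v$ path in $G-F$ either lies in $H$ or contains a vertex of degree at least $L$. In the latter case, that vertex has a surviving edge to some $s\in S$. Hence $\dist_{H-F}(u,v)\le\dist_{G-F}(u,s)+\dist_{G-F}(s,v)\le\dist_{G-F}(u,v)+2$.
\end{proof}

\section{FT Reachability in DAGs}\label{app:reach}

We prove Lemma~\ref{lem:reach}. Baswana, Choudhary and Roditty~\cite{BCR18} achieve in-degree $2^f$ in all digraphs, but their $O(2^fMN)$ running time is too slow for our purpose.

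\paragraph{Construction.}
A \emph{list} is a sequence of distinct nodes. The procedure $\Search(\cD',L,f)$ takes a spanning subgraph $\cD'$ of $\cD$ and a list $L$. It adds arcs to $\cH$ and returns a collection of lists.

First, scan $L$ in order. From each entry not yet discovered, grow a search tree through all the undiscovered nodes it can reach in $\cD'$. Add the resulting forest $T$ to $\cH$, and include in the output the list of its nodes in order of discovery. If $f=0$, this is all.

Otherwise, take the heavy path decomposition of $T$~\cite{ST83}: at each internal node, one arc to a child with a largest subtree is heavy, and the other arcs are light. The \emph{rank} of a tree arc is the number of light arcs on the tree path from a root ending with that arc. It is at most $\log N$. The arcs of rank $i$ form arc-disjoint directed paths, which we call \emph{$i$-paths}. Along a tree path from a root, ranks never decrease, and the arcs of rank $i$ form a subpath of a single $i$-path. Let $\cD'_i$ be $\cD'$ without the arcs of rank $i$.

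For each $i$ and $\ell$, collect the tracks of $\cT_\ell(P)$ over all $i$-paths $P$, directed as in $T$, and number them in binary. Every choice of at most $f$ bit positions, and of values for these bits, defines a subfamily. Let $\mathfrak U_i$ be the set of all these subfamilies, over all $\ell$. Then $|\mathfrak U_i|=\log^{O(1)}N$.

The \emph{entrances} of a track are its nodes before the pivot, and its \emph{outlets} are its nodes after the pivot. For a list $L'$ and $\cU\in\mathfrak U_i$, define the list $\Jump(L',\cU)$ as follows. Discard the tracks of $\cU$ that have no entrance in $L'$. Sort the others by the position in $L'$ of their earliest entrance. Then list the outlets of each track in turn, in path order.

For every rank $i$, the procedure computes $\cL_{i,0}=\Search(\cD'_i,L,f-1)$ and
\[
\cL_{i,p}=\bigcup_{L'\in\cL_{i,p-1}}\ \bigcup_{\cU\in\mathfrak U_i}\Search\big(\cD'_i,\Jump(L',\cU),f-1\big),\qquad p=1,\dots,f+1,
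\]
and includes all these lists in its output. We obtain $\cH$ by running $\Search(\cD,L,f)$, where $L$ consists of the root alone.

\paragraph{Size and Time Analysis.}
Let $c_f$ be the maximum number of calls in the recursion tree of a call with parameter $f$. It also bounds the number of lists returned. With $b=\log^{O(1)}N$ bounding $|\mathfrak U_i|$, we have $c_0=1$ and
\[
c_f\le1+(\log N+1)\sum_{p=0}^{f+1}c_{f-1}\,(b\,c_{f-1})^p .
\]
So $c_f=\log^{O(1)}N$ for fixed $f$. Each call adds at most one incoming arc per node and does near-linear work of its own. This gives the stated in-degree and running time.

\paragraph{Correctness.}
Fix the final subgraph $\cH$ and a set $\Phi$ of faulty arcs. Call a node \emph{alive} if the root of $\cD$ reaches it in $\cH-\Phi$. A list \emph{certifies} a node $v$ if it contains $v$, and $v$ and all earlier entries are alive. Lemma~\ref{lem:reach} follows by applying the next claim to the top-level call.

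\begin{claim}
Consider a call $\Search(\cD',L,f)$ in which $\cD'$ has at most $f$ faulty arcs. If $L$ certifies $v$, and $v$ reaches $u$ in $\cD'-\Phi$, then some returned list certifies $u$.
\end{claim}
\begin{proof}
We induct on $f$. Let $T^*$ be the part of $T$ built while scanning $L$ up to and including $v$. Its roots are certified by $L$. It contains every node reachable from $v$ in $\cD'$, and in particular all nodes of a fault-free $v$--$u$ path $R$. If $T^*$ has no faulty arc, its nodes are alive and form a prefix of the discovery order, so that list certifies $u$. This covers $f=0$.

Otherwise, let $i$ be the smallest rank of a faulty arc of $T^*$. Then $\cD'_i$ has at most $f-1$ faulty arcs.

\medskip\noindent\emph{Rerouting the path.}
If some node of $R$ has a fault-free tree path from its root, let $w$ be the last such node, and replace the part of $R$ up to $w$ by this tree path. Call the rest of $R$ its \emph{remainder}. If there is no such node, the remainder is all of $R$. In both cases $R$ starts at a node certified by $L$, and the part before the remainder has at most one segment of rank-$i$ arcs.

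Consider a rank-$i$ arc of the remainder. The tree path to its head contains a faulty arc. That arc has rank at most $i$, and by minimality exactly $i$, so it lies earlier on the same $i$-path. Thus every rank-$i$ arc of the remainder lies in one of at most $f$ intervals: the maximal fault-free subpaths of $i$-paths that immediately follow a faulty arc.

Walk along the remainder. On first using an arc of such an interval, follow the interval up to the last of its arcs that the remainder uses, and continue from there. This is possible because $\cD$ is acyclic. Now $R$ is a fault-free path consisting of at most $f+1$ subpaths of $i$-paths, separated by possibly empty paths in $\cD'_i$.

\medskip\noindent\emph{Crossing a segment.}
Suppose a list $L'$ certifies the first node $y$ of one of these subpaths, and let $y'$ be its last node. We show that $\Jump(L',\cU)$ certifies $y'$ for some $\cU\in\mathfrak U_i$.

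By Lemma~\ref{lem:tracks}, the subpath is a passage of a track $g$, for some $\ell$. The tracks for this $i$ and $\ell$ are arc-disjoint, so at most $f$ of them contain a faulty arc. For each such track other than $g$, fix a bit in which its number differs from that of $g$. This gives $\cU\in\mathfrak U_i$ that contains $g$ and no other faulty track.

The node $y$ is an entrance of $g$. So every track preceding $g$ in $\Jump(L',\cU)$ has an entrance no later than $y$ in $L'$, and this entrance is alive. Such a track is fault-free and lies in $\cH$, so all its outlets are alive. The outlets of $g$ up to $y'$ lie on the fault-free subpath from $y$, and are alive too. Hence $y'$ is certified.

\medskip
Finally, follow $R$ from its start. Apply the induction hypothesis to each piece in $\cD'_i$, and the preceding argument to each rank-$i$ subpath. If there are $p\le f+1$ such subpaths, some list in $\cL_{i,p}$ certifies $u$.
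\end{proof}

\end{document}
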